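# Invariant measures of infinite dimension and exact Sobolev regularity for supercritical fractional Schrödinger equations

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

On a closed Riemannian manifold $M$ of dimension $d$, consider

$$i\partial_tu=(-\Delta)^\alpha u+g(|u|^2)u,\qquad \alpha>0.\tag{1}$$

The Moser–Trudinger case is $g(z)=2\beta e^{\beta z}$ with $\beta>0$.

### Known results

Casteras and Monsaingeon [CM] treat the Moser–Trudinger case by the fluctuation–dissipation method of Sy [S].

- For $\alpha\le d/2<s$, they construct an invariant probability measure on $H^s$ with finite second moment and arbitrarily large data. The flow is almost surely global, and norms below $H^s$ grow at most like $\sqrt{\log |t|}$.
- For $\alpha\le1$ and $s\le\min(d/2,1+\alpha)$, they obtain stationary weak solutions, without uniqueness.

Their method needs the defocusing sign. They expect the second moments in $H^{s'}$, $s'>s$, to be infinite, and they leave the dimension of the support open.

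Longmou-Moffo and Sy [LS] obtained uniqueness and continuity for $d=2$, $\alpha=s=1$. Their measure is at least two-dimensional, and they ask whether it is carried by standing waves. For power nonlinearities, [GLS] reaches some $s\le d/2$ with polynomial growth bounds. None of these theorems excludes that almost every sample is smooth. In fact, the conclusions stated in [CM] also hold for a Gaussian measure on the constant functions. The real issue is how large and how rough an invariant measure can be.

KAM theory is a second source of invariant measures. Wang [W] constructed quasi-periodic solutions of supercritical NLS. Without external parameters, infinite-dimensional invariant tori for NLS are known for $d=\alpha=1$, near zero, with rapidly decaying amplitudes (Bernier–Grébert–Robert [BGR], Bernier–Procesi [BP]). The tori of finite regularity of Biasco–Massetti–Procesi [BMP] and the multidimensional tori of [CWW] need a convolution potential as an external parameter.

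### New results

Assume that $g=\sum g_pz^p$ is real and entire, and that the $g_p$ with $p\ge1$ are all nonnegative or all nonpositive, and not all zero. This covers $\pm2\beta e^{\beta z}$ and $\pm z^p$. Let $\mathbb T=\mathbb R/2\pi\mathbb Z$.

**Theorem 1.** *Let $M=\mathbb T^d$, and assume*

$$\alpha<\tfrac12,\quad\text{or}\quad\alpha\ge1,\quad\text{or}\quad d=1\text{ and }\alpha>\tfrac12.\tag{H}$$

*Let $s\ge0$, $\varepsilon>0$, $\xi_*>0$ and $k_1\in\mathbb Z^d$. There are $k_2,k_3,\ldots\in\mathbb Z^d$, tending to infinity with directions dense in the unit sphere, a vector $\omega\in\mathbb R^{\mathbb N}$, and a continuous injection $\iota:\mathbb T^{\mathbb N}\to H^s\cap C^0$ such that:*

1. *For every $\theta$, $t\mapsto\iota(\theta-\omega t)$ solves (1), and $\iota(\theta)$ is $\varepsilon$-close to $\xi_*e^{i(\theta_1+k_1\cdot x)}$ in $H^s\cap C^0$. The numbers $\omega_n-\omega_1$, $n\ge2$, are rationally independent.*
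2. *Every $u=\iota(\theta)$ satisfies $|\hat u(k_n)|\ge\frac12|k_n|^{-s}e^{-\sqrt{\log|k_n|}}$ for $n\ge2$. In particular, $u\notin H^{s'}$ for all $s'>s$.*
3. *Under Haar measure, $(\arg\hat u(k_i))_{i\le n}$ has a density on $\mathbb T^n$ bounded above and away from zero, for every $n$.*

**Corollary 2.** *Let $M$ be $\mathbb T^d$ or any closed Riemannian product $\mathbb T\times M'$. Let $\alpha\ne\frac12$ and $s\ge0$. There are a closed set $\Sigma\subset H^s$ and a probability measure $\mu$ on $\Sigma$ such that:*

- *Equation (1) has a global $H^s$-continuous flow on $\Sigma$ preserving $\mu$. Its solutions are unique among bounded solutions in $C_tL^2$.*
- *Every trajectory is bounded and almost periodic in $H^s$ itself, and none is quasi-periodic.*
- *All moments of $\|u\|_{H^s}$ are finite, and $\mu(\|u\|_{H^s}>K)>0$ for all $K$.*
- *$\mu(H^{s'})=0$ for every $s'>s$.*
- *$\mu$ vanishes on every set of finite Hausdorff dimension in $L^2$.*

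To my knowledge, Theorem 1 gives the first almost periodic solutions of prescribed finite regularity for a non-integrable NLS without external parameters. It also gives the first infinite-dimensional tori for such an equation that depend genuinely on all $d\ge2$ variables.

On arbitrary manifolds we prove a much simpler statement. It covers both parameter ranges of [CM], fills the gap $1+\alpha<s\le d/2$, and has the moment property expected there.

**Theorem 3.** *Let $M$ be any closed manifold, $g(z)=2\beta e^{\beta z}$ and $s>0$. Assume $s>d/2$ or $\alpha\le1$. There is an invariant probability measure $\mu$ on $H^s$, charging arbitrarily large data, with*

$$\int\|u\|_{H^s}^2\,d\mu<\infty,\qquad\int\|u\|_{H^{s'}}^2\,d\mu=\infty\quad(s'>s).$$

*Almost every solution is global, is unique among bounded solutions, and has constant Sobolev norms.*

Our measures are not the fluctuation–dissipation measures, and we prove nothing about those. The measure in Theorem 3 is carried by smooth standing waves. We do not obtain Corollary 2 for $\alpha=\frac12$ or for general $M$, and for $\frac12<\alpha<1$ its samples depend on one variable.

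### Method

We open one mode at a time, following Pöschel [P] and [BGR]. The modes are sparse and high, as in [BMP] and [H]. The starting point is a plane wave whose amplitude is a parameter, as in [FGL].

The new mode has frequency $N$ and amplitude almost $N^{-s}$, with $s$ arbitrarily small, so the first Newton steps cannot afford to lose powers of $N$. We show that the resonances of order at most $(\log N)^4$ form clusters of bounded size, and we keep them in the normal form. The first steps then lose only powers of $\log N$. By the time parameters must be excluded, the error is smaller than every power of $1/N$. The exclusion uses a separation of scales in the spirit of [EK, PX] and eigenvalue variation as in [BB].

## 2. Finite-dimensional stages

Assume (H) until Section 8. Put $\lambda(j)=|j|^{2\alpha}$ and $f(u,v)=g(uv)u$.

Fix $\mathbf k=(k_1,\dots,k_n)$. For $\ell\in\mathbb Z^n$ write $|\ell|=\sum|\ell_i|$, $[\ell]=\sum\ell_i$ and $\mathbf k\cdot\ell=\sum\ell_ik_i$. For a function $\phi$ on $\mathbb T^n$, let $\langle\phi\rangle$ be its mean, and put

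$$\phi^*(\theta)=\phi(-\theta),\qquad D=-i\partial_\theta,\qquad\|\phi\|_\sigma=\sum|\phi_\ell|e^{\sigma|\ell|}.$$

Let $U$ have real Fourier coefficients, supported on $[\ell]=1$. Then $U^*=\bar U$. With $\mathbf kx=(k_i\cdot x)_i$, the function $U(\theta+\mathbf kx-\omega t)$ solves (1) provided

$$\mathcal F(U,\omega):=\big(\lambda(\mathbf k\cdot D)-\omega\cdot D\big)U+f(U,U^*)=0.$$

Put $V=f_u(U,U^*)=V^*$, $W=f_v(U,U^*)$ and $c=\langle V\rangle$.

**Sites.** A *site* is $\mathsf x=(\ell,j,\varsigma)\in\mathbb Z^n\times\mathbb Z^d\times\{\pm1\}$. Its *sector* is $(j-\mathbf k\cdot\ell,\ \varsigma-[\ell])$. Within a sector a site is determined by $\ell$, and distances are measured by $|\ell-\ell'|$. *Translations* shift $\ell$ and fix $(j,\varsigma)$. The *reflection* is $\mathsf x\mapsto-\mathsf x$, and "even" and "odd" refer to it.

Translation-invariant matrices that do not connect different sectors form a Banach algebra under

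$$\|X\|_\sigma=\sum_\ell e^{\sigma|\ell|}\sup_{\ell_{\mathsf x}-\ell_{\mathsf x'}=\ell}|X(\mathsf x,\mathsf x')|.$$

The linearized operator is the odd matrix

$$\mathcal L=\mathcal D+\mathcal V,\qquad \mathcal D=H-\operatorname{diag}(\omega\cdot\ell),\qquad H=\operatorname{diag}(\varsigma\lambda(j)).$$

Within a sector, $\mathcal V(\mathsf x,\mathsf x')$ is the Fourier coefficient $\ell-\ell'$ of the $(\varsigma,\varsigma')$ entry of $\begin{pmatrix}V&W\\-W^*&-V\end{pmatrix}$.

Vectors in sector $0$ are functions with Fourier support in $[\ell]=\pm1$. The vector $\mathbf U=U+U^*$ is even, and $\mathbf F=\mathcal F-\mathcal F^*$ is odd. Differentiation gives

$$\delta\mathbf F=\mathcal L\,\delta\mathbf U-\delta\omega\cdot D\mathbf U,\qquad\mathcal LD_i\mathbf U=D_i\mathbf F.\tag{2}$$

A *pattern* is a partition of the sites into *classes*, each contained in a sector, such that:

- it is invariant under translations and reflection;
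- the diameters of the classes, and the oscillations of $H$ on them, are uniformly bounded;
- $\mathcal T=\{\pm(e_i,k_i,1):i\le n\}$ is a class.

Call $j$ *$J$-generic* if $|j\cdot q|\ge J$ for all $q\in\mathbb Z^d$ with $0<|q|\le J$.

**Definition.** An *$n$-stage* consists of $\mathbf k$, a pattern, a compact set $\mathcal C\subset\mathbb R^n$ of positive measure, and data $(U,\omega,\Psi,A)$ with real coefficients, depending on $\xi$ near $\mathcal C$. The matrix $\Psi$ is even and invertible. The matrix $A$ is odd and block diagonal on the classes. The maps $U,\omega,\Psi,[H,\Psi],A$ are $C^\infty$ in $\xi$, for some norm $\|\cdot\|_\sigma$ with $\sigma>0$. With $\mathcal N=\mathcal D+A$, we require uniformly on $\mathcal C$:

- **(S1)** $\mathcal F(U,\omega)=0$ and $\mathcal L\Psi=\Psi\mathcal N$.
- **(S2)** For some $\gamma,\tau>0$, the spectra of $\mathcal N$ on distinct classes $\mathcal K,\mathcal K'$ of one sector are at least $\gamma\operatorname{dist}(\mathcal K,\mathcal K')^{-\tau}$ apart.
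- **(S3)** The matrix $\mathsf T_{ii'}=(\Psi^{-1}D_{i'}\mathbf U)(e_i,k_i,1)$ is invertible.
- **(S4)** The map $\xi\mapsto(\omega_i-c)_{i\le n}$ has invertible differential.
- **(S5)** There are $J\ge1$ and $\varkappa<\frac12$ such that, for $J$-generic $j$, the site $\mathsf x=(0,j,1)$ is a class and $\|\Psi\mathbf e_{\mathsf x}-\mathbf e_{\mathsf x}\|_{\ell^1}\le\varkappa$.

By (2) and (S3), $\mathcal N$ kills the odd vectors supported on $\mathcal T$. It also maps even vectors to odd ones. Hence

$$(\mathcal N|_{\mathcal T})^2=0.\tag{3}$$

Call $\xi_0\in\mathcal C$ *good* if it is a density point and, after adjusting $\gamma$ and $\tau$, we have $|\omega(\xi_0)\cdot\ell|\ge\gamma|\ell|^{-\tau}$ whenever $\ell\ne0$ and $[\ell]=0$. By (S4), almost every point is good.

**The first stage.** For $\xi$ near $\xi_*$ take $U=\xi e^{i\theta}$ and $\omega=\lambda(k_1)+g(\xi^2)$. Each sector consists of two sites, $(\ell,j,1)$ and $(\ell-2,j-2k_1,-1)$. The two diagonal entries of $\mathcal L$ differ by $\Delta_j+O(1)$, where $\Delta_j=\lambda(j)+\lambda(j-2k_1)$.

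If $\Delta_j$ is below a large constant, make the sector a class and take $\Psi=I$ there. Otherwise make each site a class, and diagonalize by the unique $\Psi=I+O(1/\Delta_j)$ with unit diagonal. We have $\mathsf T=\xi$, and $\omega-c=\lambda(k_1)-\xi^2g'(\xi^2)$ has nonzero derivative. This is a $1$-stage.

Call $k$ *admissible* if it is $|k|^{1/(d+2)}$-generic. Among lattice points with $|k|\sim N$, the proportion that are not admissible is $O(N^{-1/(d+2)})$. Thus every open cone contains arbitrarily large admissible vectors.

**Proposition 4.** *Fix an $n$-stage and a good point $\xi_0$. For every large admissible $k$ there is an $(n+1)$-stage with wave vectors $(\mathbf k,k)$. Put $N=|k|$ and $a=N^{-s}e^{-\sqrt{\log N}}$. As $k\to\infty$, its data satisfy, uniformly in its parameter,*

$$\omega_i^+=\omega_i(\xi_0)+o(1)\quad(i\le n),\qquad U^+(\theta,\vartheta)=U^\flat(\theta)+a\big(bh_+(\theta)e^{i\vartheta}+o(1)\big).$$

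*Here $U^\flat=U(\xi_0)+o(1)$, $b\in[2,3]$, $h_+=O(1)$ and $\|h_+-1\|_0\le\frac12$. The symbols $o(1)$ and $O(1)$ refer to a norm $\|\cdot\|_{\sigma'}$ with $\sigma'>0$ independent of $k$.*

Sections 3–6 prove this proposition.

## 3. Preparing the new mode

Constants may depend on the old stage but not on $k$, which is taken large. We may decrease $\sigma$ finitely many times. Put

$$L=(\log N)^4,\qquad\eta=L^{-\tau-1}.$$

A quantity is *moderate* if it is $O(L^C)$ for some $C$. It is *negligible* if it is $O(L^{-C})$ for every $C$. Positive powers of $a$ and of $1/N$ are negligible. If $\|\phi\|_\sigma$ is moderate, the Fourier tail $|\ell|>L$ is negligible in $\|\cdot\|_{\sigma/2}$. If moreover $\|\phi\|_0$ is negligible, so is $\|\phi\|_{\sigma/2}$.

### 3.1 Two lattice lemmas

For $\alpha\ge1$ and $j,q\in\mathbb Z^d$ we have

$$|\lambda(j+q)-\lambda(j)|\ge\big|2j\cdot q+|q|^2\big|.\tag{4}$$

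**Lemma 5.** *There is $C_*=C_*(d,\alpha)\ge1$ with the following property, for any fixed $C$ and all large admissible $k$. Let $j\in\mathbb Z^d$, $E\in\mathbb R$ and $\varsigma=\pm1$. At most $C_*$ integers $|m|\le CL$ admit a vector $q_m\in\mathbb Z^d$ with $|q_m|\le CL$ and*

$$|\lambda(j+mk+q_m)-E-\varsigma m\lambda(k)|\le CL.$$

*Proof.* If $\alpha<\frac12$, subadditivity of $\lambda$ gives $|m-m'|\le|m-m'|^{2\alpha}+o(1)$ for any two solutions. Hence $|m-m'|\le1$.

If $d=1$ and $\alpha>\frac12$, the numbers $t_m=(j+mk+q_m)/k$ are $\frac12$-separated, and $|t_m|^{2\alpha}-\varsigma t_m$ is constant up to $o(1)$. This convex function of $t$ has slope of modulus at least $1$ outside a fixed interval, which bounds the number of solutions.

Let $\alpha\ge1$. After increasing $E$ by $CL$, the concave function $\psi(m)=(E+\varsigma mN^{2\alpha})^{1/\alpha}$ is defined on the convex hull of the solutions, and

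$$|j+mk+q_m|^2=\psi(m)+O(L).$$

If $|j|\le N^2/L^2$, then $|j+mk|^2-\psi(m)=o(N^2)$ at every solution. This function has second derivative at least $2N^2$, so there are at most two solutions.

If $|j|>N^2/L^2$, then $|\psi''|\le CN^{4\alpha}|j|^{2-4\alpha}$ is moderate. Thus $\psi$ is affine up to a moderate error. Suppose there are $d+3$ solutions. Let $S\subset\mathbb R^{d+3}$ be spanned by the functions $1$, $m$ and the coordinates of $q_m$ on this set. By Cramer's rule, $S^\perp$ is spanned by moderate integer vectors $w$. For each of them, expanding the square shows that

$$N^2\sum w_mm^2+2k\cdot\sum w_mmq_m$$

is moderate. The integer $\sum w_mm^2$ must vanish, and admissibility then forces $\sum w_mmq_m=0$. So $S$ is stable under multiplication by $m$. It therefore contains all polynomials in $m$, contradicting $\dim S\le d+2$. ∎

**Lemma 6.** *For every $C_1\ge1$ there is $C_2$ with the following property, for large $Q$. There is a finite list of models $(\Gamma,\varphi,T)$, with $\Gamma\subset\{q\in\mathbb Z^d:|q|\le Q\}$, $\varphi:\Gamma\to\mathbb R$ and $T\le Q^{C_2}$, such that $\sum T^{-1/2}\le Q^{-C_1}$. Every $|j|\ge Q^{C_2}$ fits a model, meaning that $\lambda(j)\ge T$ and*

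$$|\lambda(j+q)-\lambda(j)-\varphi(q)|\le1/T\quad(q\in\Gamma),$$
$$|\lambda(j+q)-\lambda(j)|\ge T\quad(q\notin\Gamma,\ |q|\le Q).$$

*Proof.* For $\alpha<1$ one model suffices, with $T=Q^{2C_1}$ and $\varphi=0$. Take for $\Gamma$ the whole ball if $\alpha<\frac12$, and $\{0\}$ if $d=1$ and $\alpha>\frac12$.

For $\alpha\ge1$ put $T_0=Q^2$ and $T_{i+1}=T_i^{C'}$, with $C'$ large. Let $E_i$ be the span of the $|q|\le Q$ with $|j\cdot q|\le T_i$. These spaces increase, so $E_i=E_{i+1}$ for some $i\le d$. There are at most $T_i^{C(d)}$ possibilities for the pair $(E_i,j|_{E_i})$. Assign to it $T=T_{i+1}$, so that the bound on the sum holds.

For $\alpha=1$, take $\Gamma=\{q\in E_i:|q|\le Q\}$ and $\varphi(q)=2j\cdot q+|q|^2$, and use (4). For $\alpha>1$, keep only the $q$ at which this $\varphi$ vanishes. Every other $|q|\le Q$ has $|j+q|^2\ne|j|^2$, so $|\lambda(j+q)-\lambda(j)|\ge C^{-1}|j|^{2\alpha-2}\ge T$ if $C_2$ is large. ∎

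### 3.2 The Floquet mode

By (S5), $\mathsf x=(0,k,1)$ is an old class. Put $c_k=A(\mathsf x,\mathsf x)$. Let $h_\pm(\theta)$ be the components of $\Psi\mathbf e_{\mathsf x}$ with $\varsigma=\pm1$. These objects and their $\xi$-derivatives are bounded uniformly in $k$. On $\mathcal C$ we have $\|h_+-1\|_0\le\frac12$. Hence $\kappa_1=\langle h_+h_+^*\rangle(\xi_0)$ lies in $[\frac14,\frac94]$.

**Lemma 7.** *At $\xi_0$, the quantities $h_-$, $\ h_+h_+^*-\kappa_1$, $\ \langle h_+^*D_ih_+\rangle$ and $\nabla(c_k-c)$ are negligible.*

*Proof.* On $\mathcal C$, (S1) gives

$$(\lambda(k+\mathbf k\cdot D)-\lambda(k)-\omega\cdot D+V-c_k)h_++Wh_-=0,$$
$$(\lambda(k+\mathbf k\cdot D)+\lambda(k)+\omega\cdot D+V+c_k)h_-+W^*h_+=0.$$

The second equation, on $|\ell|\le L$, shows that $h_-$ is negligible.

Let $\Pi$ be the identity if $\alpha<\frac12$, and the Fourier projection onto $\{\mathbf k\cdot\ell=0\}$ otherwise. For $|\ell|\le L$, the difference $\lambda(k+\mathbf k\cdot\ell)-\lambda(k)$ is negligible on the modes kept by $\Pi$. On the other modes its reciprocal is negligible, by (H), (4) and admissibility. So $\psi=\Pi h_+$ differs negligibly from $h_+$, and

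$$\omega\cdot D\psi=(\Pi V-c_k)\psi+\text{negligible}.$$

Since $\|\psi-1\|_0\le\frac12$, the function $\log\psi$ exists, and $\langle D_i\psi/\psi\rangle=0$. Dividing by $\psi$ and averaging shows that $c_k-c$ is negligible, uniformly on $\mathcal C$.

The same equation shows that $\omega\cdot D(\psi\psi^*)$ is negligible. At $\xi_0$, the Diophantine condition then makes $\psi\psi^*-\kappa_1$ negligible. Hence so is $\langle\psi^*D_i\psi\rangle=\langle\psi\psi^*\,D_i\psi/\psi\rangle$.

Finally, let $\varrho^2=N^{-1}+\sup_{\mathcal C}|c_k-c|$. The set $\mathcal C$ fills at least half of the ball of radius $\varrho$ about $\xi_0$. On that half, the linear part of $c_k-c$ is $O(\varrho^2)$. Its gradient is therefore $O(\varrho)$. ∎

### 3.3 The new pattern

Let $P_0\ge2$ bound the sizes of the old classes, and put

$$P=2C_*P_0^2,\qquad p=(PP_0)^2,\qquad r=a^{1/(2p)}.$$

The errors in (S1) are smooth and vanish on $\mathcal C$, so they vanish to infinite order at the density point $\xi_0$. From now on, replace $U,\omega,\Psi,A$ by their Taylor polynomials of degree $8p$ at $\xi_0$. Then (S1) holds up to $O(a^4)$ for complex $|\xi-\xi_0|<2r$.

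Add an angle $\vartheta$, with Fourier index $m$, wave vector $k$ and frequency $\omega_{n+1}=\lambda(k)+c_k(\xi)$. Old matrices act on the new sites diagonally in $m$, with unchanged norms. Each old class has one copy for every $m$, and we call these copies old classes too.

Sites in one new sector with the same $m$ come from one old sector. Thus (S2) gives, for any fixed $C$:

> $(*)$ At $\xi_0$, distinct old classes in one sector, with the same $m$ and within distance $CL$, have spectra more than $C\eta$ apart.

**Pieces.** Call an old class *symmetric* if its reflection is one of its translates. Since diameters are bounded, symmetric classes have bounded $|j|$.

For a non-symmetric old class $\mathcal K$, join two eigenvalues of $\mathcal N(\xi_0)|_{\mathcal K}$ if they are complex conjugate or within $\eta$ of each other. The connected components are more than $\eta$ apart. By Cramer's rule, their Riesz projections are holomorphic and moderate on a ball $|\xi-\xi_0|\le L^{-C}$. They are real for real $\xi$.

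Apply these projections to real orthonormal bases of their ranges at $\xi_0$, and label the resulting vectors by the sites of $\mathcal K$. This gives a matrix $G$ which block diagonalizes $\mathcal N|_{\mathcal K}$. Do this for one class in each orbit of translations and reflection, and extend by invariance. Take $G=I$ on singletons and on symmetric classes.

Then $G$ is even. On a ball of the same type, $G^{\pm1}$ and each of their derivatives are moderate. Call the blocks of $\mathcal N_0=G^{-1}\mathcal NG$ *pieces*. In the rest of this section, spectra are those of $\mathcal N_0(\xi_0)$. They are invariant under conjugation. A piece either is a symmetric class or has spectrum within $P_0\eta$ of a pair $\{z,\bar z\}$.

**Clusters.** Fix a constant $B\ge2$, to be chosen in Section 5. Two finite unions of pieces $Y,Y'$ in one sector are *close* if

$$\operatorname{dist}(Y,Y')\le B(L+\operatorname{diam}Y+\operatorname{diam}Y'),$$

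and *far* otherwise. They are *linked* if they are close and their spectra come within $\eta$ of each other. Define *clusters* inductively: every piece is a cluster, and so is the union of two linked clusters.

**Lemma 8.** *Every cluster has at most $P$ sites and diameter $O(L)$. The oscillation of $\mathcal D(\xi_0)$ on it is bounded independently of $B$. The maximal clusters form a pattern in which distinct close classes have spectra more than $\eta$ apart. For some $J'$ depending on $k$, each site $(0,j,1)$ with $J'$-generic $j$ is a class.*

*Proof.* If some cluster has more than $P$ sites, then one has more than $P$ and at most $2P$. So consider a cluster with at most $2P$ sites. By induction on its construction, it has diameter $O(L)$. Moreover, its pieces form a connected graph when we join those whose spectra come within $\eta$.

All symmetric classes in the cluster have the same $m$, since changing $m$ changes $j$ by at least $N/2$. If there were two, take a shortest path in the graph between distinct symmetric classes. Its intermediate pieces are non-symmetric, so the two ends have spectra within $C\eta$. This contradicts $(*)$.

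Hence the spectrum of the cluster lies within $C\eta$ of a set $\mathcal Z$ of at most $P_0$ points. This set is the spectrum of the symmetric class if there is one, and a pair $\{z,\bar z\}$ otherwise.

On an old class, all eigenvalues and all entries of $\mathcal D$ are within $O(1)$ of each other. Since $C\eta\to0$, the oscillation bound follows. Lemma 5, applied to each sign, now leaves at most $2C_*$ values of $m$. For each $m$ and each point of $\mathcal Z$, $(*)$ allows at most one old class. The cluster therefore has at most $2C_*P_0^2=P$ sites.

Overlapping clusters are linked. So the maximal clusters partition the sites, and distinct ones are not linked. The construction is invariant under translations and reflection.

By (3), the old class $\mathcal T$ has spectrum $\{0\}$. So do the singletons $\mathsf x_\pm=\pm(e_{n+1},k,1)$. These three old classes lie in one maximal cluster, for which $\mathcal Z=\{0\}$. Each site of that cluster satisfies $\varsigma|m|^{2\alpha}-m=o(1)$. As $\alpha\ne\frac12$, this forces $m\in\{0,\pm1\}$. By $(*)$, the cluster is exactly $\mathcal T^+=\mathcal T\cup\{\mathsf x_\pm\}$.

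Finally, fix $k$ and let $j$ be $J'$-generic with $J'$ very large. The class of $(0,j,1)$ contains no symmetric class. By the oscillation bound, all its sites have $\varsigma=1$. If $\alpha>\frac12$, that bound also forces them to have the same $j$. A finite class cannot contain two translates of one site, so the class is a singleton. If $\alpha<\frac12$, then $\lambda$ is nearly constant on the class, which forces $m=0$. By $(*)$ the class lies in one old class, which is a singleton by (S5). ∎

From now on, "class" means a class of the new pattern.

## 4. The Newton scheme

The new parameter is $\zeta=((\xi-\xi_0)/r,\ b)$. Define a real box and a complex neighbourhood of it by

$$\mathcal B=\{|\xi-\xi_0|\le r,\ 2\le b\le3\},\qquad\mathcal O=\{|\xi-\xi_0|<2r,\ |b-\tfrac52|<1\}.$$

Put $h=h_+e^{i\vartheta}+h_-^*e^{-i\vartheta}$, so that $h+h^*=\Psi(\mathbf e_{\mathsf x_+}+\mathbf e_{\mathsf x_-})$. By the choice of $\omega_{n+1}$,

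$$\mathcal L(h+h^*)=O(a^4).\tag{5}$$

We construct holomorphic data $Z_\nu=(U_\nu,\omega^\nu,\Psi_\nu,A_\nu)$, real for real $\zeta$, starting from

$$U_0=U+abh,\qquad\omega^0=(\omega,\omega_{n+1}),\qquad\Psi_0=\Psi G,\qquad A_0=\mathcal N_0-\mathcal D.$$

They will satisfy

$$\|\mathcal F(U_\nu,\omega^\nu)\|_{\sigma_\nu}\le a\epsilon_\nu,\qquad\mathcal L_\nu\Psi_\nu=\Psi_\nu(\mathcal N_\nu+R_\nu),\qquad\|R_\nu\|_{\sigma_\nu}\le\epsilon_\nu,\tag{6}$$

where

$$\epsilon_0=aL^C,\qquad\epsilon_{\nu+1}=\epsilon_\nu^{3/2},\qquad\sigma_\nu=\frac\sigma2\Big(1+\frac1{\nu+1}\Big).$$

By (5), this holds for $\nu=0$ on $\mathcal O$.

Put $K_\nu=(\log\epsilon_\nu)^2$. Step $\nu$ is *early* if $K_\nu\le L$, and *late* otherwise. Since $K_0=O(\log^2N)$, any fixed number of initial steps are early. With $\tau_1$ to be chosen in Section 5, set

$$\Lambda_\nu=L,\quad\rho_\nu=\eta/2\quad\text{(early)};\qquad\Lambda_\nu=NK_\nu,\quad\rho_\nu=\Lambda_\nu^{-\tau_1}\quad\text{(late)}.$$

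At late steps $\epsilon_\nu=e^{-\sqrt{K_\nu}}$ with $\sqrt{K_\nu}>\log^2N$. Thus, for each fixed $C$ and all large $k$,

$$\epsilon_\nu\le\Lambda_\nu^{-C}\quad\text{for all }\nu.\tag{7}$$

In this section, $\lesssim$ hides a factor $\Lambda_\nu^C$ with $C$ independent of $\nu$.

We use two facts about a matrix of bounded size which is a scalar plus a moderate matrix. If its eigenvalues have modulus at least $\rho\in(0,1)$, its inverse is $O((L/\rho)^C)$. This holds in any operator norm in which the hypothesis holds, by Cayley–Hamilton, or by a Neumann series if the scalar is large. Also, a perturbation of size $\delta<1$ moves the spectrum by $O(L^C\delta^{1/C})$.

**Lemma 9.** *Assume (6), and that the preceding increments satisfy (8) below. Suppose that, on some domain, distinct classes of one sector at distance at most $K_\nu$ have $\mathcal N_\nu$-spectra at least $\rho_\nu$ apart. Then on that domain there is $Z_{\nu+1}$ satisfying (6), with*

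$$\|\delta U\|+\max_{i\le n}|\delta\omega_i|\lesssim a\epsilon_\nu,\qquad|\delta\omega_{n+1}|+\|\delta\Psi\|+\|\delta A\|+N^{-2\alpha}\|[H,\delta\Psi]\|\lesssim\epsilon_\nu.\tag{8}$$

*Proof.* Drop the index $\nu$. We pass from $\sigma_\nu$ to $\sigma_{\nu+1}$ in a fixed number of equal decrements. A derivative $D$ then costs a factor $\lesssim1$, and a Fourier tail beyond $K-1$ gains a factor $\epsilon$. By (7) and (8), $U$ is bounded, $\Psi^{\pm1}$ and $A$ are moderate, and $\|D_{n+1}U\|\lesssim a$.

*Correcting the torus.* Form the matrix of (S3) for the current data, and divide its last column by $a$. For $Z_0$ the result is $\begin{pmatrix}\mathsf T&0\\O(a)&b\end{pmatrix}$. Later changes are negligible, so it has bounded inverse. We can therefore choose $\delta\omega$, satisfying (8), so that the odd vector

$$y=\Psi^{-1}(\delta\omega\cdot D\mathbf U-\mathbf F)$$

vanishes on $\mathcal T^+$. Moreover $\|y\|\lesssim a\epsilon$.

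By (2), $\|\mathcal N\Psi^{-1}D_1\mathbf U\|\lesssim\epsilon$, while the restriction of $\Psi^{-1}D_1\mathbf U$ to $\mathcal T^+$ is bounded below. By (7), $\mathcal N|_{\mathcal T^+}$ has an eigenvalue of modulus less than $\rho/2$. So on every other class of sector $0$ within distance $K$ of $\mathcal T^+$, the inverse of $\mathcal N$ has weighted norm $\lesssim1$.

Let $w=\mathcal N^{-1}y$ on these classes and $w=0$ elsewhere. This vector is even, and we put $\delta\mathbf U=\Psi w$. By (2), the new error is

$$\Psi(\mathcal Nw-y+Rw)-\delta\omega\cdot D\,\delta\mathbf U+O(\|\delta U\|^2),$$

which has norm $\lesssim a\epsilon^2$.

*Correcting the conjugation.* After this change, $\Psi^{-1}\mathcal L_{\nu+1}\Psi=\mathcal N+\delta\mathcal D+R'$, where

$$R'=R+\Psi^{-1}\big([\delta\mathcal D,\Psi]+\delta\mathcal V\,\Psi\big),\qquad\|R'\|\lesssim\epsilon.$$

Let $\delta A$ be the block diagonal part of $R'$. Let $R''$ be its part connecting classes at distance greater than $K$. Solve

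$$[\mathcal N,X]=\delta A+R''-R'$$

on each remaining pair $\mathcal K\times\mathcal K'$, with $X=0$ elsewhere.

On such a pair, $X\mapsto[\mathcal N,X]$ has dimension at most $P^2$, and its eigenvalues have modulus at least $\rho$. It is a scalar plus a moderate operator, also in the supremum norm weighted by $e^{\sigma'|\ell_{\mathsf x}-\ell_{\mathsf x'}|}$, where $\sigma'$ is the current width. Thus every weighted entry of $X$ is $\lesssim\epsilon$. Only $O((K+L)^{n+1})$ differences $\ell_{\mathsf x}-\ell_{\mathsf x'}$ occur, so $\|X\|\lesssim\epsilon$. By uniqueness, $X$ is translation invariant, even, and real for real $\zeta$. The equation also gives $\|[H,X]\|\lesssim N^{2\alpha}\epsilon$, and (6) gives $\|[H,\Psi]\|\lesssim N^{2\alpha}$.

Set $\Psi_{\nu+1}=\Psi(I+X)$ and $A_{\nu+1}=A+\delta A$. Then

$$(I+X)R_{\nu+1}=R''+[\delta\mathcal D,X]+R'X-X\,\delta A,$$

so $\|R_{\nu+1}\|\lesssim\epsilon^2$. Now (7) gives (6). ∎

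**Domains.** The spectra of distinct close classes are $\eta$-separated for $\mathcal N_0(\xi_0)$. Such classes are within distance $O(L)$, so varying $\zeta$ and adding the increments changes their separation negligibly. They remain $\eta/2$-separated throughout. In particular, all early steps work on the whole of $\mathcal O$. For these steps put $\mathcal C_\nu=\mathcal B$.

At a late step, let $\mathcal C_\nu$ be the set of $\zeta\in\mathcal C_{\nu-1}$ such that

$$\text{far classes at distance in }(K_{\nu-1},K_\nu]\text{ have }\mathcal N_\nu\text{-spectra at least }2\rho_\nu\text{ apart.}\tag{9}$$

Perform the step on the complex $\Lambda_\nu^{-\tau_2}$-neighbourhood of $\mathcal C_\nu$, with $\tau_2\gg\tau_1$.

Lemma 9 applies there. Indeed, by (7) and (8), all increments from step $\nu'$ onwards reduce a separation imposed at step $\nu'$ by less than $\rho_{\nu'}/2$. Cauchy estimates on the increments show that $\omega^\nu$ and $A_\nu$ have moderate derivatives on the new neighbourhood. Moving within it therefore costs less than $\rho_\nu/2$.

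Multiply each late increment by a smooth cutoff which equals $1$ on $\mathcal C_\nu$, is supported in the neighbourhood of half the radius, and has $q$-th derivatives $O_q(\Lambda_\nu^{q\tau_2})$. This extends $Z_\nu$ smoothly to a real neighbourhood of $\mathcal B$, without changing it on $\mathcal C_{\nu-1}$.

By (8), Cauchy estimates and $\epsilon_\nu=e^{-\sqrt{K_\nu}}$, the extensions converge in $C^\infty$ to data $Z_\infty$, and so do the commutators $[H,\Psi_\nu]$. For each fixed $q$, in the $C^q$ norm with respect to $\zeta$,

$$Z_\nu-Z_0=O(L^Ca),\qquad U_\nu-U_0=O(L^Ca^2),\qquad Z_\infty-Z_3=O(a^3).\tag{10}$$

Since $r^p=a^{1/2}$, the $\xi$-derivatives of $Z_\nu-Z_0$ of order at most $p$ are negligible.

## 5. Most parameters survive

Fix a late step and put $K=K_\nu$. In this section $c_0$ and $C_0$ denote positive constants independent of $B$.

Translate a pair in (9) so that $\mathcal K'\ni(0,j,\varsigma)$, and $\mathcal K$ contains a site of index $\ell\in\mathbb Z^{n+1}$ with $|\ell|=\operatorname{dist}(\mathcal K,\mathcal K')$. Then

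$$|[\ell]|\le2,\qquad K/3\le|\ell|\le K,\qquad L+\operatorname{diam}\mathcal K+\operatorname{diam}\mathcal K'<|\ell|/B.$$

Write

$$\omega^\nu\cdot\ell=\sum_{i\le n}\ell_i(\omega_i^\nu-\omega^\nu_{n+1})+[\ell]\,\omega^\nu_{n+1}.$$

We have $\sum_{i\le n}|\ell_i|\ge|\ell|/2-1$. By Lemma 7 and (10), the $\xi$-differential of $(\omega_i^\nu-\omega_{n+1}^\nu)_{i\le n}$ is close to the invertible matrix in (S4). So there is a unit vector $v\in\mathbb R^n$ such that

$$\partial_v(\omega^\nu\cdot\ell)\ge c_0|\ell|\quad\text{on }\mathcal B,\qquad\partial_v=v\cdot\nabla_\xi.\tag{11}$$

A set meeting each $\xi$-line of direction $v$ in length at most $\delta$ has relative measure at most $C\delta/r\le CN^{s+1}\delta$ in $\mathcal B$.

Apply Lemma 6 with $Q=2NK$ and a large $C_1$. We choose $B$, then $C_1$, then $\tau_1$.

### Pairs with $|j|\ge Q^{C_2}$

By reflection, assume $\varsigma=1$. Let $(\Gamma,\varphi,T)$ be a model fitted by $j$. Define

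$$Y_\ell=\{\ell':|\ell'-\ell|\le2|\ell|/B,\ [\ell']=0,\ (\mathbf k,k)\cdot\ell'\in\Gamma\}.$$

Define $Y_0$ in the same way, with the same radius and centre $0$. On each of these sets consider the real symmetric matrix

$$\mathsf H=\operatorname{diag}\big(\varphi((\mathbf k,k)\cdot\ell')-\omega^\nu\cdot\ell'\big)+\big((V_\nu)_{\ell'-\ell''}\big).$$

The two matrices depend on $\ell$ and the model, but not otherwise on $j$.

Suppose the pair violates (9) at $\zeta\in\mathcal C_{\nu-1}$, with eigenvalues $z,z'$. Both are within a moderate distance of $\lambda(j)$. Let $y$ be an $\ell^1$-normalized eigenvector for $z$ on $\mathcal K$, and put $\phi=\Psi_\nu y$. Then

$$L^{-C}\le\|\phi\|_{\ell^1}\le L^C,\qquad\|(\mathcal L_\nu-z)\phi\|_{\ell^1}\le L^C\epsilon_\nu.$$

Outside the ball defining $Y_\ell$, the norm of $\phi$ is at most $L^Ce^{-\sigma|\ell|/(2B)}$. Both errors are smaller than any fixed power of $1/Q$.

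At sites of that ball outside $Y_\ell$, Lemma 6 gives $|\mathcal D-z|\ge T/2$, because $T\ge Q^{2C_1}$ dominates $|\omega^\nu\cdot\ell'|$. So $\phi$ has norm at most $L^C/T$ on those sites. Its restriction to $Y_\ell$ is therefore an approximate eigenvector of $\mathsf H$, for the value $z-\lambda(j)$, with relative $\ell^2$ error at most $K^C/T\le T^{-1/2}$.

The same argument applies to $z'$ and $Y_0$. For large $\tau_1$, the two symmetric matrices thus have eigenvalues within $3T^{-1/2}$ of each other.

The ordered eigenvalues of $\mathsf H|_{Y_\ell}+\omega^\nu\cdot\ell$ and of $\mathsf H|_{Y_0}$ are Lipschitz in $\xi$, with constant $C_0|\ell|/B$. For large $B$, (11) shows that each difference of eigenvalues of the two matrices $\mathsf H$ is monotone along $v$, with slope of modulus at least $1$. Sum over $\ell$, over pairs of eigenvalues and over models. For large $C_1$, the excluded relative measure is at most

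$$CN^{s+1}K^{3n+3}\sum T^{-1/2}\le1/Q.$$

### Pairs with $|j|<Q^{C_2}$

There are at most $Q^C$ such pairs. We first undo $G$, whose derivatives are only moderate.

Let $\hat{\mathcal K}'$ be the union of the old classes meeting $\mathcal K'$. It has at most $PP_0$ sites. The spectrum of $\mathcal N_\nu|_{\mathcal K'}$ is contained in that of

$$G\big(\mathcal N_\nu|_{\mathcal K'}\oplus\mathcal N_0|_{\hat{\mathcal K}'\setminus\mathcal K'}\big)G^{-1}.$$

By (10), this matrix differs negligibly from the old matrix $\mathcal N|_{\hat{\mathcal K}'}$, together with its $\xi$-derivatives up to order $p$. By Lemma 8, it equals $\varsigma\lambda(j)I$ plus a matrix of norm at most $C_0$, with derivatives at most $C_0(1+\operatorname{diam}\mathcal K')$. Do the same for the translate $\mathcal K-\ell$.

The differences $z-z'$ in (9) are then eigenvalues of a real matrix of size $p'\le p$, namely the Sylvester operator $X\mapsto N_1X-XN_2$ of the two enlarged blocks $N_1,N_2$. It has the form

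$$S=(e-\omega^\nu\cdot\ell)I+E,\qquad\|E\|\le C_0,\qquad\|\partial_v^qE\|\le C_0|\ell|/B\quad(1\le q\le p),$$

where $e$ is constant. A violation of (9) implies $|e-\omega^\nu\cdot\ell|\le C_0+1$ and $|\det S|\le C\rho_\nu$. By (11), the first inequality defines an interval on each line of direction $v$.

On that interval, expand the determinant and differentiate $p'$ times. Terms with an undifferentiated factor are $O(|\ell|^{p'-1})$. The remaining terms that contain an entry of $E$ total at most $C_0|\ell|^{p'}/B$. The last term is $p'!\,(-\partial_v(\omega^\nu\cdot\ell))^{p'}$. For large $B$, (11) gives

$$|\partial_v^{p'}\det S|\ge1.$$

The standard sublevel lemma states that $|F^{(q)}|\ge1$ on an interval implies $|\{|F|\le\delta\}|\le C_q\delta^{1/q}$. These pairs therefore exclude relative measure at most $Q^C\rho_\nu^{1/p}$, which is at most $1/Q$ for large $\tau_1$.

Summing both cases over $\nu$, the compact set $\mathcal C^+=\bigcap\mathcal C_\nu$ has relative measure $1-o(1)$ in $\mathcal B$.

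## 6. The twist condition

On $\mathcal C^+$, the data $Z_\infty$ satisfy (S1) by (6). They satisfy (S2) by (9) and the separation of close classes. Condition (S3) was maintained in Lemma 9. Condition (S5) follows from Lemma 8 and (10), since $G=I$ on old singletons. The asymptotics in Proposition 4 follow from (10) and Lemma 7. It remains to prove (S4).

We first compute with $Z_3$, on all of $\mathcal O$. Write $U_3=U+\phi$, $\phi=abh+w$ and $\delta=\omega^3-\omega^0$. By (8) and (6),

$$w=O(L^Ca^2),\qquad\delta_i=O(L^Ca^2)\ \ (i\le n),\qquad\delta_{n+1}=O(L^Ca),\qquad\mathcal F(U_3,\omega^3)=O(a^4).$$

Let $\mathfrak n$ denote any negligible quantity. Lemma 7 holds throughout $\mathcal O$, since $r$ is negligible.

Subtracting the equations for $U_3$ and $U_0$ gives

$$\big(\lambda((\mathbf k,k)\cdot D)-\omega^3\cdot D\big)w=O(L^Ca^2).$$

For $m=\pm2$ and $|\ell|\le L$, this multiplier has modulus at least $N^{2\alpha}/C$, because $2^{2\alpha}\ne2$. So the harmonics $e^{\pm2i\vartheta}$ of $w$ have size $a^2\mathfrak n$.

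Now expand $\langle\mathcal F(U_3,\omega^3)\,h^*\rangle=O(a^4)$ about $(U,\omega^0)$. Derivatives of $f$ are evaluated at $(U,U^*)$. Put $\chi=\langle f_{uu}w+f_{uv}w^*\rangle$ and

$$\kappa_2=\langle f_{uuv}\rangle(\xi_0)=\sum_{q\ge1}g_q\,q^2(q+1)\langle|U(\xi_0)|^{2q-2}\rangle.$$

By the assumption on $g$, $\kappa_2\ne0$. The terms of the expansion are as follows.

- The constant term is $O(a^4)$. So is the term linear in $\phi$, by (5), because $d_U\mathcal F$ is symmetric for the bilinear form $\langle\phi_1\phi_2^*\rangle$.
- The frequency term $-\langle(\delta\cdot DU_3)h^*\rangle$ equals $-ab\,\delta_{n+1}(\kappa_1+\mathfrak n)+a^3\mathfrak n$, by Lemma 7.
- The terms quadratic in $abh$ have only even harmonics in $\vartheta$ and contribute zero.
- The terms bilinear in $abh$ and $w$ contribute
$$ab\,\big\langle(f_{uu}w+f_{uv}w^*)hh^*+(f_{uv}w+f_{vv}w^*)h^{*2}\big\rangle=ab\,\kappa_1\chi+a^3\mathfrak n.$$
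Here the second product involves only the harmonics $\pm2$ of $w$, up to a negligible factor.
- Among the terms cubic in $abh$, only $\frac12f_{uuv}h^2h^*$ survives averaging against $h^*$, up to a negligible error. They contribute $\frac12a^3b^3\kappa_1^2\kappa_2+a^3\mathfrak n$.

All other terms are $O(L^Ca^4)$. Therefore

$$\delta_{n+1}=\chi+\tfrac12a^2b^2\kappa_1\kappa_2+a^2\mathfrak n.$$

Expanding $c[U_3]=\langle f_u(U_3,U_3^*)\rangle$ in the same way gives

$$c[U_3]-c=\chi+a^2b^2\kappa_1\kappa_2+a^2\mathfrak n.$$

The unknown $\chi$ cancels in the difference:

$$\omega_{n+1}^3-c[U_3]=\lambda(k)+(c_k-c)(\xi)-\tfrac12\kappa_1\kappa_2a^2b^2+a^2\mathfrak n,$$
$$\omega_i^3-c[U_3]=(\omega_i-c)(\xi)+O(L^Ca^2)\qquad(i\le n).$$

Apply Cauchy estimates, Lemma 7 and (10). The differential of $(\omega_i^\infty-c[U_\infty])_{i\le n+1}$ in the variables $(\xi,b)$ is

$$\begin{pmatrix}\mathsf J+o(1)&O(L^Ca^2)\\ \mathfrak n&-\kappa_1\kappa_2a^2b+o(a^2)\end{pmatrix},$$

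where $\mathsf J$ is the old differential in (S4) at $\xi_0$. The Schur complement is $-\kappa_1\kappa_2a^2b+o(a^2)\ne0$. This proves (S4), and with it Proposition 4. ∎

## 7. Proofs of Theorem 1 and Corollary 2

**Proof of Theorem 1.** Start from the first stage. Apply Proposition 4 repeatedly, choosing a good point each time. Take the successive $k_n$ in a sequence of cones that makes their directions dense. This gives exact solutions $(U^{(n)},\omega^{(n)})$. Put

$$\|U\|_*=\sum_\ell|U_\ell|\,(1+|\ell|)\,(1+|\mathbf k\cdot\ell|)^s.$$

Since $aN^s\to0$, we may prescribe any $\varepsilon_n\le\varepsilon_{n-1}/2$ after stage $n$ and then take $k_{n+1}$ so large that

$$\|U^{(n+1)}-U^{(n)}\|_*+\max_{i\le n}|\omega_i^{(n+1)}-\omega_i^{(n)}|\le\varepsilon_n.$$

Let $(U,\omega)$ be the limit, and put $\iota(\theta)(x)=U(\theta+\mathbf kx)$. Absolute convergence makes $\iota$ continuous into $H^s\cap C^0$. The finite-stage solutions converge to $\iota(\theta-\omega t)$ in this space, locally uniformly in $t$. The limit therefore solves (1).

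The Fourier coefficient at $k_i$ of $x\mapsto U^{(n)}(\theta+\mathbf kx)$ is

$$z_i^{(n)}(\theta)=\sum_{\mathbf k\cdot\ell=k_i}U^{(n)}_\ell e^{i\ell\cdot\theta}.$$

We claim that, if the $k_n$ grow fast enough, the $z_i^{(n)}$ with $i\le n$ do not vanish and $\Theta_n=(\arg z_i^{(n)})_{i\le n}$ is a diffeomorphism of $\mathbb T^n$. This is clear for $n=1$. By Proposition 4, in $C^1$,

$$z_i^{(n+1)}=z_i^{(n)}+o(1)\quad(i\le n),\qquad z_{n+1}^{(n+1)}=ab\,e^{i\vartheta}\big(\psi_0(\theta)+o(1)\big).$$

Here $\psi_0$ is the part of $h_+$ with $\mathbf k\cdot\ell=0$. The contribution of $U^\flat$ to the last coefficient has $|\ell|\ge N/C$, so it is $o(a)$.

We have $|\psi_0-1|\le\frac12$, and $\psi_0$ is bounded in $C^2$. Thus the maps $(\Theta_n(\theta),\ \vartheta+\arg\psi_0(\theta))$ lie in a $C^1$-compact family of diffeomorphisms. Diffeomorphisms form a $C^1$-open set, which proves the claim. We also get $|z_{n+1}^{(n+1)}|\ge\frac34a$.

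Now choose $\varepsilon_n$ so small that any change of size $2\varepsilon_n$ has the following properties.

- It preserves the lower bound in assertion 2 for $k_n$, and the closeness in assertion 1.
- It preserves $\omega\cdot\ell\ne0$ for all $\ell\in\mathbb Z^n$ with $[\ell]=0$ and $0<|\ell|\le n$.
- For each fixed $(\theta_i)_{i>n}$, the first $n$ phases remain a diffeomorphic function of $(\theta_i)_{i\le n}$, with Jacobian within a factor $2$ of that of $\Theta_n$.
- Applying $\Theta_n^{-1}$ to these phases recovers $(\theta_i)_{i\le n}$ within $1/n$.

The first two properties give assertions 1 and 2. The third, with Fubini's theorem, gives assertion 3. The fourth shows that $\iota$ is injective. ∎

**Proof of Corollary 2.** Use Theorem 1 on $\mathbb T^d$ when (H) holds. Otherwise use it on the circle factor: on functions of that variable, (1) is the one-dimensional equation.

Take $k_1=e_1$, a small $\varepsilon$, and $\xi_*=m$ for each integer $m\ge1$. Let $\Sigma$ be the union of the resulting tori, and let $\mu=\sum2^{-m}\mu_m$, where $\mu_m$ is the image of Haar measure. The tori are compact, disjoint and locally finite in $H^s$. This gives closedness of $\Sigma$, continuity of the flow, invariance, almost periodicity, finite moments and large data.

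Each $e^{-i\omega_nt}$ is a continuous function of $u(t)$. Rational independence therefore excludes quasi-periodicity. The nonlinearity is Lipschitz on bounded sets, so Duhamel's formula and Gronwall's inequality in $L^2$ give uniqueness. Assertion 2 gives $\mu(H^{s'})=0$.

On each torus, the moduli $|\hat u(k_i)|$ are bounded below. So the first $n$ phases are Lipschitz for the $L^2$ distance. Assertion 3 then gives

$$\mu_m(E)\le C_{m,n}(\operatorname{diam}E)^n\quad\text{for every }n.$$

Hence sets of finite Hausdorff dimension are null. ∎

## 8. Proof of Theorem 3

We look for smooth real solutions of

$$(-\Delta)^\alpha\phi+g(\phi^2)\phi=\varpi\phi.\tag{12}$$

Each gives a standing wave $e^{-i\varpi t}\phi$. It suffices to show that $\|\phi\|_{H^{s'}}^2/(1+\|\phi\|_{H^s}^2)$ is unbounded over such solutions, for every $s'>s$.

Indeed, choose $\phi_m$ for which this ratio exceeds $2^m$ with $s'=s+1/m$. Give the uniform measure on the circle $\{e^{i\theta}\phi_m\}$ the weight $2^{-m}/(1+\|\phi_m\|_{H^s}^2)$. Add a rotation-invariant Gaussian measure on the constants, and normalize. The resulting measure has all the stated properties, with uniqueness proved as in Section 7.

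Put $g_R(z)=g(\min(z,R))$ and $G_R(z)=\int_0^zg_R$. On the sphere $\|\phi\|_{L^2}=b$ in real $H^\alpha$, consider

$$I(\phi)=\|\phi\|_{\dot H^\alpha}^2+\int G_R(\phi^2).$$

This functional is even, $C^1$ and bounded below. It satisfies the Palais–Smale condition, because $g_R$ is bounded and $H^\alpha\subset L^2$ is compact. By the Lusternik–Schnirelmann theorem [St, Chapter II.5], its minimax values $I_n$ over symmetric sets of genus at least $n$ are critical values.

Let $\lambda_n$ be the $n$-th eigenvalue of $(-\Delta)^\alpha$. Then $I_n\ge b^2\lambda_n$, and $I_n$ is at most the maximum of $I$ on the sphere in the span of the first $n$ eigenfunctions. A critical point at level $I_n$ solves (12) with $g_R$ in place of $g$. If $\phi^2\le R$, it solves (12) itself. It is then smooth, by iterating the Moser estimate

$$\|g(\phi^2)\phi\|_{H^\sigma}\le C(\sigma,\|\phi\|_\infty)\|\phi\|_{H^\sigma}.$$

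**The case $s>d/2$.** Take $R=1$, $N^{2\alpha}=\lambda_n$ and $b=N^{-s}$. Then $\varpi=N^{2\alpha}+O(1)$, so

$$\big|((-\Delta)^\alpha+N^{2\alpha})\phi\big|\le CN^{2\alpha}|\phi|.$$

Smooth spectral cutoffs at frequency $2^i$ have $L^p\to L^q$ norm $O(2^{id(1/p-1/q)})$ [BGT, Section 2]. Summing over dyadic blocks gives

$$\big\|((-\Delta)^\alpha+N^{2\alpha})^{-1}\big\|_{L^p\to L^q}\le CN^{-2\alpha+d(1/p-1/q)}\quad\text{if }0<d(1/p-1/q)<2\alpha.$$

Finitely many applications yield $\|\phi\|_\infty\le CN^{d/2-s}<1$ for large $n$.

By (12), the part of $\phi$ at frequencies outside $[N/2,2N]$ is $O(N^{-2\alpha})$ relative to $\phi$, both in $L^2$ and in $H^s$. Hence $\|\phi\|_{H^s}\le C$, while $\|\phi\|_{H^{s'}}\ge N^{s'-s}/C\to\infty$.

**The case $\alpha\le1$.** Take $b=1$ and $n$ large. We have $I_n\le C_n$ uniformly in $R$, and $G_R\le zg_R\le(1+\beta R)G_R$. For large $R$ it follows that

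$$g(0)<\lambda_n\le\varpi\le(1+\beta R)C_n<g(R).$$

Let $g(z_0)=\varpi$, and test the equation for $\pm\phi$ against $(\pm\phi-\sqrt{z_0})_+$. The term containing $(-\Delta)^\alpha$ is nonnegative, since $\alpha\le1$. This gives $\phi^2\le z_0<R$.

We thus obtain solutions $\phi_n$ of (12) with

$$\|\phi_n\|_{L^2}=1,\qquad g(\phi_n^2)\le\varpi_n,\qquad\varpi_n\to\infty.$$

Suppose they were bounded in $H^s$. A subsequence would converge in $L^2$ and almost everywhere to a function of norm $1$. Divide (12) by $\varpi_n$. The first term tends to zero in distributions, and the second tends to zero in $L^2$ by dominated convergence. The limit would therefore be zero, a contradiction.

So $\|\phi_n\|_{H^s}$ is unbounded. The interpolation inequality $\|\phi_n\|_{H^{s'}}\ge C^{-1}\|\phi_n\|_{H^s}^{s'/s}$ completes the proof. ∎

## References

- [BB] M. Berti, P. Bolle, *Quasi-periodic solutions with Sobolev regularity of NLS on $\mathbb T^d$ with a multiplicative potential*, arXiv:1012.1427.
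- [BGR] J. Bernier, B. Grébert, T. Robert, *Infinite dimensional invariant tori for nonlinear Schrödinger equations*, arXiv:2412.11845.
- [BGT] N. Burq, P. Gérard, N. Tzvetkov, *Strichartz inequalities and the nonlinear Schrödinger equation on compact manifolds*, Amer. J. Math. 126 (2004).
- [BMP] L. Biasco, J. E. Massetti, M. Procesi, *Small amplitude weak Sobolev almost periodic solutions for the 1d NLS*, arXiv:2106.00499.
- [BP] J. Bernier, M. Procesi, *Lagrangian invariant tori for completely resonant nonlinear Schrödinger equations*, arXiv:2610.26044.
- [CM] J.-B. Casteras, L. Monsaingeon, *Invariant measures and global well-posedness for a fractional Schrödinger equation with Moser–Trudinger type nonlinearity*, arXiv:2110.01267.
- [CWW] H. Cong, X. Wu, Y. Wu, *The existence of full dimensional tori for d-dimensional nonlinear Schrödinger equation*, arXiv:2106.13160.
- [EK] L. H. Eliasson, S. Kuksin, *KAM for the nonlinear Schrödinger equation*, Ann. of Math. 172 (2010).
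- [FGL] E. Faou, L. Gauckler, C. Lubich, *Sobolev stability of plane wave solutions to the cubic nonlinear Schrödinger equation on a torus*, Comm. PDE 38 (2013).
- [GLS] S. Gueye, F. G. Longmou-Moffo, M. Sy, *Probabilistic global-wellposedness for the energy-supercritical Schrödinger equations on compact manifolds*, arXiv:2502.08812.
- [H] G. Huang, *Infinite-dimensional invariant tori for generalized Benjamin–Ono equations on the circle*, arXiv:2612.03140.
- [LS] F. G. Longmou-Moffo, M. Sy, *NLS with exponential nonlinearity on compact surfaces*, arXiv:2602.12163.
- [P] J. Pöschel, *On the construction of almost periodic solutions for a nonlinear Schrödinger equation*, Ergodic Theory Dynam. Systems 22 (2002).
- [PX] M. Procesi, X. Xu, *Quasi-Töplitz functions in KAM theorem*, SIAM J. Math. Anal. 45 (2013).
- [S] M. Sy, *Almost sure global well-posedness for the energy supercritical Schrödinger equations*, arXiv:1905.03866.
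- [St] M. Struwe, *Variational Methods*, Springer.
- [W] W.-M. Wang, *Energy supercritical nonlinear Schrödinger equations: quasiperiodic solutions*, Duke Math. J. 165 (2016).
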